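\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\J}{\mathcal J}
\newcommand{\p}{\partial}
\newcommand{\Av}{\operatorname{Av}}

\title[Schr\"odinger map flows with small Besov data]{Global Schr\"odinger map flows to K\"ahler manifolds with small data in the critical Besov space $\dot B^{d/2}_{2,\infty}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Schr\"odinger map flows from $\R^d$, $d\ge2$, to a compact K\"ahler manifold are global and scatter whenever the smooth initial datum is small in $\dot B^{d/2}_{2,\infty}$. The threshold depends only on $d$ and the target, and not on the energy, the $\dot H^{d/2}$ norm or the regularity to be propagated. The flow extends continuously to all small data in $\dot B^{d/2}_{2,\infty}$, with no condition at spatial infinity. In particular, small homogeneous data generate self-similar solutions. The main new tool is an $L^4$ estimate for magnetic Schr\"odinger equations whose potential is small at each scale but not summable over scales.
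\end{abstract}
\maketitle

\section{Introduction}

Let $\N\subset\R^N$ be an isometrically embedded compact K\"ahler manifold of complex dimension $n$, with complex structure $J$. The Hamiltonian flow of the Dirichlet energy of maps $\R^d\to\N$ is the Schr\"odinger map flow
\begin{equation}\label{SL}
\p_tu=J\nabla_a\p_au,\qquad u(0)=\phi .
\end{equation}
Here $\nabla$ is the connection on $u^*T\N$, and $a$ is summed from $1$ to $d$. The equation is invariant under $u\mapsto u(\lambda^2t,\lambda x)$. The spaces $\dot B^{d/2}_{2,q}$ are critical for this scaling, and $q=2$ gives $\dot H^{d/2}$. The largest of them has the seminorm
\[
\|\phi\|_B:=\|\phi\|_{\dot B^{d/2}_{2,\infty}}=\sup_{k\in\mathbb Z}2^{kd/2}\|P_k\phi\|_{L^2}.
\]

We recall the closest earlier work. Local existence is due to Ding--Wang \cite{DW} and McGahagan \cite{Mc}. For the target $\mathbb S^2$, small data are global in $\dot B^{d/2}_{2,1}$, $d\ge3$ (Ionescu--Kenig \cite{IK}), and in $\dot H^{d/2}$ (Bejenaru--Ionescu--Kenig \cite{BIK} for $d\ge4$, Bejenaru--Ionescu--Kenig--Tataru \cite{BIKT} for $d\ge2$). Li \cite{Li1,Li2} proved the $\dot H^{d/2}$ theorem for all compact K\"ahler targets. Smallness in $B$ was considered by Smith \cite{Sm2} for $d=2$ and subthreshold energy, by Dodson \cite{Do} for $d\ge3$ and $\N=\mathbb S^2$, and by Dodson--Marzuola \cite{DM} for $d=2$ and compact K\"ahler targets. In \cite{Do,DM} the condition is $\|\phi\|_B\le\epsilon(\|\phi\|_{\dot H^{d/2}})$, with a threshold depending on the critical Sobolev norm. Large data may blow up when $d=2$ \cite{MRR,Pe}.

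We remove the dependence on the Sobolev norm, in all dimensions $d\ge2$ and for all compact targets. For $Q\in\N$, let $\Q_Q$ be the set of maps $\phi:\R^d\to\N$ with $\phi-Q\in H^\infty=\bigcap_mH^m$.

\begin{Theorem}\label{T1}
Let $d\ge2$. There is $\epsilon_*=\epsilon_*(d,\N)>0$ such that, if $\phi\in\Q_Q$ and $\|\phi\|_B\le\epsilon_*$, then \eqref{SL} has a unique global solution $u\in C(\R;\Q_Q)$. It has the following properties.
\begin{enumerate}
\item For all $\sigma\ge d/2$ and $1\le q\le\infty$,
\begin{equation}\label{unif}
\sup_{t\in\R}\|u(t)\|_{\dot B^\sigma_{2,q}}\le C_\sigma\|\phi\|_{\dot B^\sigma_{2,q}} .
\end{equation}
\item If $\tilde\phi\in\Q_Q$ is another such datum, with solution $\tilde u$, then for $0\le s\le d/2-1$,
\begin{equation}\label{lip}
\sup_{t\in\R}\|u(t)-\tilde u(t)\|_{\dot H^s}\le C\|\phi-\tilde\phi\|_{\dot H^s}.
\end{equation}
\item There are $\phi_\pm\in H^\infty(\R^d;T_Q\N)$ such that, as $t\to\pm\infty$, $u(t)-Q\to0$ in $L^\infty$ and $u(t)-Q-e^{tJ\Delta}\phi_\pm\to0$ in every $H^m$.
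\end{enumerate}
\end{Theorem}

Since the threshold is uniform, one can pass to the limit and solve the equation for every small datum in $B$.

\begin{Theorem}\label{T2}
Let $d\ge2$, let $\epsilon_1=\epsilon_1(d,\N)>0$ be small, and let $\mathfrak B$ be the set of measurable $\phi:\R^d\to\N$ with $\|\phi\|_B\le\epsilon_1$. Every $\phi\in\mathfrak B$ is a limit in $L^2_{\rm loc}$ of data as in Theorem \ref{T1}, with varying base points. For every such approximation, the solutions converge in $L^2_{\rm loc}(\R^d)$, locally uniformly in $t$, to the same map $u=S\phi$. Moreover:
\begin{enumerate}
\item $S$ is continuous on $\mathfrak B$ for these notions of convergence. The map $u$ has $\p_xu\in L^2_{\rm loc}(\R^{1+d})$, solves \eqref{SL} in the weak form \eqref{ext}, and satisfies \eqref{unif} with $\sigma=d/2$.
\item If $\phi$ is homogeneous of degree zero, then $u(\lambda^2t,\lambda x)=u(t,x)$ for all $\lambda>0$.
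\item Let $0\le s\le d/2-1$, $\sigma\ge d/2$ and $Y=\dot H^s\cap\dot H^\sigma$. Then $S$ is continuous from $\mathfrak B\cap(Q+Y)$ to $Q+C_b(\R;Y)$. For these data \eqref{unif} and \eqref{lip} hold, and $u(t)-Q-e^{tJ\Delta}\phi_\pm\to0$ in $Y$ for suitable $\phi_\pm$.
\end{enumerate}
\end{Theorem}

\noindent{\bf Remark 1.1.} These statements contain Theorems 1.1 and 1.2 of \cite{Li2}, where $d\ge3$, smallness is measured in $\dot H^{d/2}$, and the threshold for the uniform bounds depends on $\sigma$. To our knowledge the uniform threshold in $B$ is new in every dimension, even for $\mathbb S^2$. For rough data we prove uniqueness among limits of small smooth solutions. We do not claim it among all weak solutions.

\smallskip
\noindent{\bf Remark 1.2.} Any smooth nonconstant map $\mathbb S^{d-1}\to\N$ that is close to a constant in $C^{d}$ defines a homogeneous $\phi\in\mathfrak B$ with infinite $\dot H^{d/2}$ norm. Its approximations are data for Theorem \ref{T1} with arbitrarily large $\dot H^{d/2}$ norm. Self-similar solutions were known under equivariant symmetry \cite{GSZ}, and in the presence of Gilbert damping \cite{GL}.

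\smallskip
\noindent{\bf Notations.} $P_{\le k}$ has symbol $\varphi(2^{-k}\xi)$, where $\varphi$ is radial, equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. We put $P_k=P_{\le k}-P_{\le k-1}$, $f_k=P_kf$ and $f_{[k]}=\sum_{|j-k|\le3}f_j$. For real $h$, $P_{\le h}$ is defined by piecewise linear interpolation. The symbol $\p^m$ denotes spatial derivatives of order $m$. For $M,L>0$ we set
\[
\tau_{M,L}(k)=2^{-Mk}\quad(k\ge0),\qquad \tau_{M,L}(k)=2^{Lk}\quad(k\le0).
\]
Implicit constants depend on $d$ and $\N$, and on $m,M$ when these occur. The smallness thresholds never depend on $m$ or $M$.

\subsection{Moving frames}
Let $e:\C^n\to T_u\N$ be a unitary frame, and let $A_\alpha=e^{-1}\nabla_\alpha e$, $\alpha\in\{t,1,\dots,d\}$, be the skew-Hermitian connection coefficients. If $u_\lambda$ is a family of solutions, then differentiation of \eqref{SL} shows that $\chi=e^{-1}\p_\lambda u$ solves
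\begin{equation}\label{lin}
\p_t\chi=i\Delta\chi+\A\chi+V\chi .
\end{equation}
Here, with $\mathbf R$ the curvature tensor of $\N$,
\begin{equation}\label{AV}
\A\chi=i\big(A_a\p_a\chi+\p_a(A_a\chi)\big),\qquad
V\chi=-A_t\chi+iA_aA_a\chi+ie^{-1}\mathbf R(e\chi,\p_au)\p_au .
\end{equation}
The operator $\A$ is skew-adjoint, and $V$ is a real-linear matrix. In particular, each component of $\psi=e^{-1}\p u$ solves \eqref{lin}.

\subsection{Road map for the proof of Theorem \ref{T1}}

\emph{Step 1. The gauge.} We transport a frame in parallel along the mollifications of $u$. This is a relative of the microlocal gauge of Tao and Tataru \cite{Ta1,Tat}. It writes each coefficient as a sum over scales, as do the caloric gauge \cite{Ta2} and Li's dynamic separation \cite{Li1}, but no heat flow has to be estimated.

\emph{Step 2. Bilinear estimates.} Each scale of $A$ perturbs a high frequency wave by $O(\epsilon_*^2)$, and these contributions cannot be summed. We therefore keep the low frequency part of $\A$ in the linear operator. Bilinear estimates for separated frequencies survive, because they need only conservation of mass. Deriving such estimates from conservation laws follows Planchon--Vega \cite{PV}, Smith \cite{Sm1}, Dodson \cite{Do}, Ifrim--Tataru \cite{IT} and Zhang--Zhou \cite{ZZ}.

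\emph{Step 3. The $L^4$ estimate.} As in \cite{DM,ZZ}, comparable frequencies are handled in $L^4_{t,x}$. This estimate must now be proved for the magnetic flow itself. We decompose $f(x)f(y)$ according to the relative frequency $2^\nu$ of its two factors. Scales of $A$ below $2^\nu$ barely change the relative frequency, and scales above $2^\nu$ meet only a small part of the wave. This restores summability. It is the main new step.

\emph{Step 4. Bootstrap.} A single estimate for \eqref{lin} then gives the critical bound, all higher bounds and the Lipschitz bound. We use Tao's frequency envelopes \cite{Ta1}.

\section{Preliminaries}

\subsection{The extrinsic equation}
Let $\pi(p)$ be the orthogonal projection onto $T_p\N$, and let $\J=J\pi$, a skew-symmetric matrix. Then \eqref{SL} reads
\begin{equation}\label{ext}
\p_tu=\J(u)\Delta u=\p_a\big(\J(u)\p_au\big)-\p_a\big(\J(u)\big)\p_au .
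\end{equation}
We use the following local result \cite{DW,Mc}. There is $m_0=m_0(d)$ such that each $\phi\in\Q_Q$ has a unique solution $u\in C([-T,T];\Q_Q)$, with $T$ bounded below in terms of $\|\phi-Q\|_{H^{m_0}}$.

\begin{Lemma}\label{diff}
Let $u,\tilde u$ be smooth solutions whose first and second spatial derivatives are bounded. If $z=u-\tilde u\in C^1_tH^2_x$, then $|\frac d{dt}\|z\|_{L^2}^2|\le C\|z\|_{L^2}^2$, where $C$ depends on these bounds.
\end{Lemma}
\begin{proof}
We have $\p_tz=\J(u)\Delta z+O(|z|)$. By skew-symmetry it suffices to bound $\langle z,\p_a(\J(u))\p_az\rangle$ by $C|z|^2$. Since $J$ is parallel, $\pi(u)\p_a(\J(u))\pi(u)=0$. The normal components of $z$ and $\p_az$ at $u$ are $O(|z|^2)$ and $O(|z|)$ respectively, and the bound follows.
\end{proof}

Let $\Pi\in C_c^\infty(\R^N;\R^N)$ agree with the nearest point projection near $\N$. If $\phi$ takes values in $\N$, then averaging over the ball $B(x,2^{-h})$ gives
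\begin{equation}\label{dist}
\operatorname{dist}(P_{\le h}\phi(x),\N)\lesssim2^{hd/2}\|\phi-P_{\le h}\phi\|_{L^2}+2^{-h}\|\p P_{\le h}\phi\|_{L^\infty}\lesssim\|\phi\|_B .
\end{equation}
We also use two standard estimates:
\begin{align}
2^{kd/2}\|P_kG(w)\|_{L^2}&\lesssim\sum_j\tau_{M,1}(k-j)\,2^{jd/2}\|w_j\|_{L^2},\label{moser}\\
\|gf\|_{\dot H^s}&\lesssim(\|g\|_{L^\infty}+\|g\|_B)\|f\|_{\dot H^s},\qquad0\le s\le d/2-1.\label{mult}
\end{align}
In the first, $G$ is smooth, $|w|\lesssim1$, and $P_{\le j}w$ tends uniformly to a constant as $j\to-\infty$. It follows by summing $G(P_{\le j}w)-G(P_{\le j-1}w)$ over $j$. The second follows from the paraproduct decomposition.

\subsection{Function spaces}
Let $I=[0,T]$. Space-time norms are taken over $I$, and $L^p$ means $L^p_{t,x}$ for functions of $(t,x)$. Put
\[
K_k(x)=2^{kd}\langle2^kx\rangle^{-d-1},\qquad\M_kF=(K_k*|F|^2)^{1/2}.
\]
Then $K_j*K_k\lesssim K_{\min(j,k)}$, $\|\M_kF\|_{L^\infty_x}\lesssim2^{kd/2}\|F\|_{L^2_x}$ and $|P_k(FG)|\lesssim\M_kF\,\M_kG$. If $F$ has spectrum in $|\xi|\lesssim2^k$, then $|\p^mF|\lesssim2^{mk}\M_kF$.

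We call a seminorm \emph{admissible} if $\|F\|_X=\sup_{\mu}\|F\|_{L^2(\mu)}$, where $\mu$ runs over a family of measures on $I\times\R^d$ that is invariant under spatial translations. Examples are $L^\infty_tL^2_x$, $L^4$ and $\sup_y\||F(\cdot+y)||f|\|_{L^2}$ for fixed $f$. The operators $\M_k$, and spatial convolutions with finite measures, are bounded on every admissible $X$.

We write $\Av[F,G]$ for any expression $\int F(\cdot+w)G(\cdot+w')\,d\mu(w,w')$, where $\mu\ge0$ has mass $O(1)$ and the translations are spatial. The commutator of a multiplier at frequency $2^k$ with a function $g$ satisfies
\begin{equation}\label{comm}
|[P_k,g]F|\lesssim2^{-k}\Av[|\p g|,|F|].
\end{equation}

\begin{Lemma}\label{seq}
Let $0<M'<M$ and $0<L'<L$. Let $x,y\ge0$ be sequences, with $x$ bounded and $x\le y+\eta\,\tau_{M,L}*x$. If $\eta$ is small in terms of the four exponents, then $x\lesssim\tau_{M',L'}*y$.
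\end{Lemma}
\begin{proof}
Iterate the inequality, using $\tau_{M,L}\in\ell^1$ and $\tau_{M,L}*\tau_{M',L'}\lesssim\tau_{M',L'}$.
\end{proof}

\subsection{Two linear lemmas}

\begin{Lemma}\label{flux}
Let $\ell\in\R^D$ with $1\le|\ell|\le2$. Let $\Phi\in C^1(I;L^2(\R^D))$ be vector valued, with spectrum in a compact subset of $\{\lambda/(16d)\le\ell\cdot\xi\le16d\lambda\}$. Suppose that
\[
\p_t\Phi=i\Delta\Phi+\B\Phi+\mathcal G,\qquad \B\Phi(X)=\int b(t,X,w)\Phi(X-w)\,d\mu(w),
\]
where $\B(t)$ is skew-adjoint, $|b|\le1$, $\mu\ge0$ is finite and $\int|w|\,d\mu\le\eta\lambda$. If $\eta$ is small in terms of $d$, then
\[
\Lambda:=\sup_r\int_I\int_{\ell\cdot X=r}|\Phi|^2\lesssim\lambda^{-1}\big(\|\Phi\|_{L^\infty_tL^2}^2+\||\mathcal G||\Phi|\|_{L^1}\big).
\]
\end{Lemma}
\begin{proof}
Normalize $|\ell|=1$, and let $m^2$ be the bracket on the right. By Bernstein's inequality $\Lambda<\infty$. Differentiate the mass in the half space $\{\ell\cdot X>r\}$. As $\B$ is skew-adjoint, it contributes only through its commutator with the indicator function of the half space. For fixed $w$ this commutator is supported in a slab of width at most $|w|$. Hence
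\[
\sup_r\Big|\int_I\int_{\ell\cdot X=r}\operatorname{Im}\langle\p_\ell\Phi,\Phi\rangle\Big|\lesssim m^2+\eta\lambda\Lambda .
\]
Take a real Schwartz function $\zeta_0$ with $\zeta_0(0)=1$ and spectrum in $|\xi|\le1/(64d)$, and put $\zeta=\zeta_0(\lambda(\ell\cdot X-r_0))$. Then $\ell\cdot\xi\approx\lambda$ on the spectrum of $\zeta\Phi$. Bernstein's inequality and Plancherel's theorem give
\[
\int_I\int_{\ell\cdot X=r_0}|\Phi|^2\lesssim\lambda\|\zeta\Phi\|_{L^2}^2
\lesssim\iint\operatorname{Im}\langle\p_\ell(\zeta\Phi),\zeta\Phi\rangle
=\iint\zeta^2\operatorname{Im}\langle\p_\ell\Phi,\Phi\rangle .
\]
The right side is $\lesssim\lambda^{-1}m^2+\eta\Lambda$. Take the supremum over $r_0$ and absorb the last term.
\end{proof}

We combine this lemma with an elementary bound. For $\Psi\ge0$, a unit vector $\theta$ and any $w\in\R^d$,
\begin{equation}\label{slab}
\int_I\iint K_j(x-y+w)\Psi(t,x,y)\lesssim2^{j(d-1)}\sup_r\int_I\int_{\theta\cdot(x-y)=r}\Psi .
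\end{equation}

Let $R_\nu$ be the multiplier on $\R^d_x\times\R^d_y$ whose symbol is that of $P_\nu$ evaluated at $\xi-\eta$. The next lemma concerns a fixed time and is proved in the Appendix.

\begin{Lemma}\label{whit}
If $f\in L^2(\R^d)$ has compact spectrum, then
\[
\|f\|_{L^4}^4\lesssim\sum_\nu\iint K_\nu(x-y)\,|R_\nu(f\otimes f)|^2\,dx\,dy .
\]
\end{Lemma}

\section{Estimates of moving frame dependent quantities}

Let $u\in C(I;\Q_Q)$ be a solution, and let $\epsilon_0=\epsilon_0(d,\N)$ be small. In this section we assume
\[
\gamma_k:=2^{kd/2}\|u_k\|_{L^\infty_tL^2_x}\le2\epsilon_0\qquad\text{for all }k.
\]
By \eqref{dist}, the maps $u^h=P_{\le h}u$ stay near $\N$. Put $v^h=\Pi(u^h)$. Since $\sum_k\|u_k\|_{L^\infty}<\infty$, the curve $h\mapsto v^h(t,x)$ has finite length and joins $Q$ to $u(t,x)$. Fix a unitary frame at $Q$ and let $e^h$ be its parallel transport along this curve. It remains unitary because $\N$ is K\"ahler. Our gauge is $e=e^{+\infty}$.

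Define $A^h,\A^h,V^h$ from $(v^h,e^h)$ by \eqref{AV}, and put $E^h=(u^h,e^h)$. From now on $A$ denotes the spatial coefficients. Because $u-Q\in C^1(I;H^\infty)$, all these quantities converge as $h\to\pm\infty$, uniformly with all spatial derivatives, and $A^h,V^h\to0$ as $h\to-\infty$. For any of them we write $\delta_kg=g^k-g^{k-1}$. Set
\[
\beta_k=\M_k\p u_k,\qquad U_k=\sum_{j\le k}\beta_j,\qquad W_k=U_k+\sum_{j>k}(j-k)\M_k\p u_j .
\]
Note that $\beta_k\le U_k\lesssim\epsilon_02^k$.

\begin{Lemma}\label{gauge}
Let $G$ be smooth and $g^h=G(E^h)$. For all $m\ge0$,
\begin{equation}\label{incr}
|\p^m\delta_kg|\lesssim2^{(m-1)k}\beta_k,\qquad
|\p^m\delta_kA|\lesssim2^{(m-1)k}\beta_kU_k,\qquad
|\p^m\delta_kV|\lesssim2^{mk}\beta_kW_k .
\end{equation}
In particular $|\p^mA^k|\lesssim\epsilon_02^{(m+1)k}$.
\end{Lemma}
\begin{proof}
Let $k-1<h<k$. We have $|\p^mu_k|\lesssim2^{(m-1)k}\beta_k$ and $|\p^{m+1}u^h|\lesssim2^{mk}U_k$. The map $E^h$ stays in a fixed compact set and solves $\p_hE^h=\mathcal X(E^h)u_k$, with $\mathcal X$ smooth. By induction on $m\ge1$,
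\[
|\p_h\p^mE^h|\le C\epsilon_0|\p^mE^h|+C_m\epsilon_02^{mh},
\]
where $C$ is independent of $m$. Gronwall's inequality from $h=-\infty$ gives $|\p^mE^h|\lesssim\epsilon_02^{mh}$. The first bound now follows from $\p_hg^h=G'(E^h)\mathcal X(E^h)u_k$.

Since $\nabla_he^h=0$, we have $\p_hA^h_\alpha=(e^h)^{-1}\mathbf R(\p_hv^h,\p_\alpha v^h)e^h$. This is a bilinear expression in $(u_k,\p_\alpha u^h)$ whose coefficients are smooth functions of $E^h$. For spatial $\alpha$ we obtain the second bound, and hence the third bound for the term $A_aA_a$ of $V$. The curvature term of $V^h$ is quadratic in $\p u^h$ with coefficients of the same kind. Differentiating it in $h$ gives the third bound for that term.

It remains to treat $A_t$, for which we need $|\p^m\p_tu^h|\lesssim2^{(m+1)k}W_k$. By \eqref{ext},
\[
|\p^m\p_tu^h|\lesssim2^{mk}\big(2^k\M_k\p u+(\M_k\p u)^2\big).
\]
Let $\mu_j=\M_k\p u_j$. Then $\mu_j\lesssim\beta_j$ for $j\le k$, so $\M_k\p u\le\sum_j\mu_j\lesssim W_k$. Also $\mu_j\lesssim\epsilon_02^{\min(j,k)}$, because $d\ge2$. Therefore
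\[
(\M_k\p u)^2\le2\sum_j\mu_j\sum_{j'\le j}\mu_{j'}\lesssim2^k\sum_j\big(1+(j-k)_+\big)\mu_j\lesssim2^kW_k.\qedhere
\]
\end{proof}

A \emph{frequency envelope} is a bounded sequence $c_k\ge0$ with $c_k\le2^{|j-k|/100}c_j$ for all $j,k$.

\begin{Lemma}\label{prod}
Let $c$ be a frequency envelope with $\gamma_j+2^{j(d/2-1)}\|F_j\|_{L^\infty_tL^2_x}\lesssim c_j$, where $F\in L^\infty_tL^2_x$. Let $g=G(E^\kappa)$ with $\kappa\in\mathbb Z\cup\{+\infty\}$. For every admissible $X$ and every $M$,
\[
\|P_k(gF)\|_X\lesssim\sum_{|j-k|\le4}\|F_j\|_X+c_k\sum_j\tau_{M,3/4}(k-j)\big(\|F_j\|_X+1_{j\le\kappa}\|\p u_j\|_X\big).
\]
\end{Lemma}
\begin{proof}
By \eqref{incr}, for every $M$,
\begin{equation}\label{gj}
|P_jg|\lesssim\sum_{h\le\kappa}2^{-M(j-h)_+}2^{-h}K_j*\beta_h,\qquad\text{hence}\qquad\|P_jg\|_{L^\infty_tL^2_x}\lesssim2^{-jd/2}c_j .
\end{equation}
The terms $P_k(gF_j)$ with $|j-k|\le4$ give the first sum. The terms with $j\le k-5$ add up to $P_k(g_{[k]}P_{\le k-5}F)$. For these we use $\|P_{\le k-5}F\|_{L^\infty}\lesssim c_k2^k$ and the first bound in \eqref{gj}. For $j\ge k+5$,
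\[
|P_k(gF_j)|=|P_k(g_{[j]}F_j)|\lesssim\M_kg_{[j]}\,\M_kF_j\lesssim2^{(k-j)d/2}c_j\,\M_kF_j ,
\]
and $2^{(k-j)d/2}c_j\le2^{3(k-j)/4}c_k$.
\end{proof}

\section{Bilinear estimates}

Using angular cutoffs, write $P_k=\sum_\theta P_{k,\theta}$, where $\theta$ runs over the $2d$ signed coordinate vectors and $\theta\cdot\xi\ge2^k/(4d)$ on the support of the symbol of $P_{k,\theta}$. Let $\tilde P_{k,\theta}$ have a smooth real symbol which equals $1$ on that support and is supported in
\[
\Omega_{k,\theta}=\{|\xi|\le2^{k+2},\ \theta\cdot\xi\ge2^k/(8d)\}.
\]
All symbols are dilates of those with $k=0$. Fix an integer $C_0$ with $2^{C_0-12}\ge16d$, and put
\[
\B_{k,\theta}=\tilde P_{k,\theta}\,\A^{k-C_0}\,\tilde P_{k,\theta}.
\]
This operator is bounded and skew-adjoint. It has the form required in Lemma \ref{flux}, with $\int|w|\,d\mu\lesssim\|A^{k-C_0}\|_{L^\infty}\lesssim\epsilon_02^k$.

A \emph{$(k,\theta)$-wave} is a function $f\in C^1(I;L^2(\R^d;\C^n))$ with spectrum in $\Omega_{k,\theta}$. Its \emph{source} is $G=(\p_t-i\Delta-\B_{k,\theta})f$, and its \emph{size} is
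\[
[f]=\|f\|_{L^\infty_tL^2_x}+2^{-k(d-2)/4}\|f\|_{L^4}+\||f||G|\|_{L^1}^{1/2}.
\]
We put $[\chi]_k=\sum_\theta[P_{k,\theta}\chi]$ and $a_k=2^{k(d/2-1)}[\psi]_k$, summing over the $d$ components of $\psi$. Our bootstrap hypothesis, in force until it is closed in Section \ref{sec6}, is
\begin{equation}\label{H}
\sup_k(a_k+\gamma_k)\le\epsilon_0 .
\end{equation}
From now on $c_k=\sup_j2^{-|j-k|/100}(a_j+\gamma_j)$, so that $c_k\le\epsilon_0$.

\begin{Lemma}\label{bil}
If $f$ is a $(k,\theta)$-wave, $g$ is a $(j,\theta')$-wave and $j\le k$, then
\[
\sup_y\||f||g(\cdot+y)|\|_{L^2}\lesssim2^{j(d-1)/2-k/2}[f][g].
\]
\end{Lemma}
\begin{proof}
If $j>k-C_0$, use the $L^4$ norms. Otherwise apply Lemma \ref{flux} to $f(x)\otimes g(y)$ with $\ell=(\theta,-\theta)$ and $\lambda=2^k$. Then use $|g|^2\lesssim K_j*|g|^2$ and \eqref{slab}.
\end{proof}

We now transfer these bounds from $\psi$ to $\p u=e\psi$. Lemmas \ref{prod} and \ref{seq} show that, for every admissible $X$ with $\sup_k\|\p u_k\|_X<\infty$,
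\begin{equation}\label{transfer}
\|\p u_k\|_X\lesssim\sum_j\tau_{d,2/3}(k-j)\|\psi_j\|_X .
\end{equation}
Let $\omega=\tau_{(d-1)/2,1/2}$. Let $b_k$ be the least constant such that
\begin{equation}\label{bk}
\begin{gathered}
\|\p u_k\|_{L^\infty_tL^2_x}\le b_k2^{k(1-d/2)},\qquad\|\p u_k\|_{L^4}\le b_k2^{-k(d-2)/4},\\
\sup_y\||\p u_k(\cdot+y)||f|\|_{L^2}\le b_k\,\omega(k-l)[f]\quad\text{for all $l,\theta$ and all $(l,\theta)$-waves $f$.}
\end{gathered}
\end{equation}

\begin{Lemma}\label{weights}
We have $\gamma_k\lesssim b_k\lesssim c_k$ and, for every $M$,
\begin{equation}\label{bineq}
b_k\lesssim\sum_{|j-k|\le4}a_j+c_k\big(\tau_{M,1/4}*(a+b)\big)_k .
\end{equation}
Moreover, for every $(l,\theta)$-wave $f$ and every $y$,
\begin{equation}\label{wt}
\|\beta_h(\cdot+y)f\|_{L^2}\lesssim b_h\,\omega(h-l)[f],\qquad\|W_h(\cdot+y)f\|_{L^2}\lesssim\big(1+(l-h)_+\big)c_l[f].
\end{equation}
\end{Lemma}
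\begin{proof}
Each inequality in \eqref{bk} has the form $\|\p u_k\|_X\le b_kw_k$, where $X$ is admissible and $w_j\le w_k/\tau_{d/2,1/2}(k-j)$. In each case $\sup_k\|\p u_k\|_X$ is finite, because $u$ is smooth and $I$ is bounded. Also $\|\psi_j\|_X\lesssim a_jw_j$, by the definition of $a_j$ and Lemma \ref{bil}. So \eqref{transfer} gives $b\lesssim\tau_{d/2,1/6}*a\lesssim c$, and Lemma \ref{prod} gives \eqref{bineq}. The first bound in \eqref{wt} holds because the operators $\M_k$ are bounded on $X$. For the same reason the second follows from
\[
\sum_j\big(1+(j-h)_+\big)c_j\,\omega(j-l)\lesssim\big(1+(l-h)_+\big)c_l.\qedhere
\]
\end{proof}

\section{The $L^4$ estimate for the magnetic flow}

By scaling we take $k=0$ in the proofs of this section, and we put $\kappa=-C_0$. We first need a transfer lemma for norms on hyperplanes.

\begin{Lemma}\label{lateral}
Let $H\ge0$ with $\|H\|_{L^\infty_tL^1_x}\le1$, and put
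\[
\|F\|_X^2=\sup_r\int_I\int_{\theta\cdot(x-x')=r}H(t,x)|F(t,x')|^2 .
\]
If $\|\psi_j\|_X\lesssim\epsilon_02^{j(1-d/2)}$ for $j\le\kappa+10$, then $\|\p u_j\|_X\lesssim\epsilon_02^{j(1-d/2)}$ for $j\le\kappa$.
\end{Lemma}
\begin{proof}
The seminorm $X$ is admissible, and $\|P_jF\|_X\lesssim2^{j/2}\|P_jF\|_{L^2}$ by Bernstein's inequality. In particular the sequence $x_j=1_{j\le\kappa}\|\p u_j\|_X$ is bounded. Write
\[
\p u=e^\kappa P_{\le\kappa+6}\psi+\rho,\qquad\rho=(e-e^\kappa)\psi+\sum_{l>\kappa+6}e^\kappa\psi_l .
\]
For $j\le\kappa$ we may replace $e^\kappa\psi_l$ by $e^\kappa_{[l]}\psi_l$ in $P_j\rho$. By \eqref{incr}, \eqref{gj} with $M=1$, and \eqref{wt},
\[
\|P_j\rho\|_{L^2}\lesssim\epsilon_0^2\Big(\sum_{h>\kappa}\sum_l2^{-h}+\sum_{h\le\kappa}\sum_{l>\kappa}2^{-l}\Big)\omega(h-l)2^{l(1-d/2)}\lesssim\epsilon_0^2 .
\]
Hence $\|P_j\rho\|_X\lesssim\epsilon_0^22^{j/2}\le\epsilon_02^{j(1-d/2)}$. Lemma \ref{prod}, applied to $e^\kappa P_{\le\kappa+6}\psi$, now gives
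\[
x_j\lesssim\epsilon_02^{j(1-d/2)}+\epsilon_0(\tau_{d+1,3/4}*x)_j ,
\]
and Lemma \ref{seq} finishes the proof.
\end{proof}

\begin{Proposition}\label{L4}
Every $(k,\theta)$-wave $f$ with zero source satisfies $[f]\lesssim\|f(0)\|_{L^2}$.
\end{Proposition}
\begin{proof}
The $L^2$ norm is conserved, so only the $L^4$ norm is at issue. Let $\Phi=f(x)\otimes f(y)$. For $h\le\kappa$ let $\mathbf B_h$ be the sum of the two copies of $\tilde P_{0,\theta}(\delta_h\A)\tilde P_{0,\theta}$ acting in $x$ and in $y$. For $h>\kappa$ let $\mathbf B_h=0$. Then $\p_t\Phi=i\Delta\Phi+\sum_h\mathbf B_h\Phi$.

Split $R_\nu=\sum_\vartheta R_{\nu,\vartheta}$ in the same way as $P_\nu$, and put $\Phi_\nu=R_{\nu,\vartheta}\Phi$. We suppress $\vartheta$, which takes $2d$ values. Only $\nu\le5$ occur, and
\[
\Big(\p_t-i\Delta-\sum_{h\le\nu}\mathbf B_h\Big)\Phi_\nu=\mathcal G_\nu:=\sum_{h\le\nu}[R_{\nu,\vartheta},\mathbf B_h]\Phi+\sum_{h>\nu}R_{\nu,\vartheta}\mathbf B_h\Phi .
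\]
Let $m_\nu^2$ be the maximum over $\vartheta$ of $\|\Phi_\nu\|_{L^\infty_tL^2}^2+\||\mathcal G_\nu||\Phi_\nu|\|_{L^1}$. This sequence is bounded, since $\sum_h\|\mathbf B_h\|_{L^2\to L^2}\lesssim1$.

\emph{Step 1. Reduction to $\sum m_\nu^2$.} The operator $\sum_{h\le\nu}\mathbf B_h$ has the form required in Lemma \ref{flux}, with $\int|w|\,d\mu\lesssim\|A^{\min(\nu,\kappa)}\|_{L^\infty}\lesssim\epsilon_02^\nu$. Apply that lemma to $\Phi_\nu$ with $\ell=(\vartheta,-\vartheta)$ and $\lambda=2^\nu$. With Lemma \ref{whit} and \eqref{slab}, we get
\begin{equation}\label{red}
\|f\|_{L^4}^4\lesssim\sum_{\nu\le5}2^{\nu(d-2)}m_\nu^2\lesssim\sum_\nu m_\nu^2 .
\end{equation}

\emph{Step 2. Weighted bounds for $\Phi_\nu$.} We claim that for $h\le\kappa$ and all $w\in\R^d$,
\begin{equation}\label{Uh}
\|U_h(t,x+w)\Phi_\nu(t,x,y)\|_{L^2_{t,x,y}}\lesssim\epsilon_02^{h/2-(h-\nu)_+/4}m_\nu .
\end{equation}
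By symmetry, the same then holds with $U_h(t,y+w)$.

The $x$-frequency of $\Phi_\nu$ lies in $\Omega_{0,\theta}$. For $j\le\kappa+10$ we may therefore apply Lemma \ref{flux} to $\Phi_\nu(x,y)\otimes P_{j,\theta'}\psi(x')$, with $\ell=(\theta,0,-\theta)$ and $\lambda=1$. This verifies the hypothesis of Lemma \ref{lateral} for $H=m_\nu^{-2}\int|\Phi_\nu|^2dy$. Next, the relative frequency of $\Phi_\nu$ is $O(2^\nu)$, so
\[
|\Phi_\nu(x,y)|^2\lesssim\int K_\nu(z)|\Phi_\nu(x-z,y+z)|^2dz ,
\]
and thus $H\lesssim K_\nu*H$. For $j\le\kappa$, Lemma \ref{lateral} and \eqref{slab} now give
\begin{align*}
\iint\beta_j(x+w)^2H\,dx\,dt&\lesssim\iint\big(K_{\min(j,\nu)}*|\p u_j|^2\big)(x+w)\,H\,dx\,dt\\
&\lesssim\epsilon_0^22^{\min(j,\nu)(d-1)}2^{j(2-d)}\le\epsilon_0^22^{\min(j,\nu)} .
\end{align*}
Summing the square roots over $j\le h$ proves \eqref{Uh}.

\emph{Step 3. The source.} The operator $\mathbf B_h$ is a finite sum of terms $T(\delta_hA)T'$, acting in $x$ or in $y$, where $T,T'$ are convolutions with fixed Schwartz functions. These convolutions commute with $R_{\nu,\vartheta}$. Insert $\Phi=\sum_{\nu'}\Phi_{\nu'}$ into $\mathcal G_\nu$. We claim that the term with indices $(h,\nu')$ is bounded by
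\[
2^{-\max(h,\nu,\nu')}\Av[U_h^2,|\Phi_{\nu'}|].
\]
Indeed, $|\delta_hA|\lesssim2^{-h}U_h^2$ and $|\p\delta_hA|\lesssim U_h^2$ by \eqref{incr}. If $\nu'\le\nu+4$ and $h>\nu$, use the first of these bounds. If $\nu'\le\nu+4$ and $h\le\nu$, use the second, together with the analogue of \eqref{comm} for $R_{\nu,\vartheta}$. If $\nu'\ge\nu+5$, then $R_{\nu,\vartheta}\Phi_{\nu'}=0$, so the term is $R_{\nu,\vartheta}\mathbf B_h\Phi_{\nu'}$. There we may replace $\delta_hA$ by $(\delta_hA)_{[\nu']}$, which is bounded by $2^{-\max(h,\nu')}K_{\nu'}*U_h^2$. This proves the claim.

By the Cauchy--Schwarz inequality and \eqref{Uh},
\begin{align*}
\||\mathcal G_\nu||\Phi_\nu|\|_{L^1}&\lesssim\epsilon_0^2\,m_\nu\sum_{\nu'}m_{\nu'}\sum_h2^{h-\max(h,\nu,\nu')}\,2^{-(h-\nu)_+/4-(h-\nu')_+/4}\\
&\lesssim\epsilon_0^2\,m_\nu\sum_{\nu'}2^{-|\nu-\nu'|/4}m_{\nu'} .
\end{align*}
The $L^2$ identity for $\Phi_\nu$ then gives $m_\nu\lesssim\|R_\nu\Phi(0)\|_{L^2}+\epsilon_0^2(\tau_{1/4,1/4}*m)_\nu$. By Lemma \ref{seq} and Young's inequality,
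\[
\sum_\nu m_\nu^2\lesssim\sum_\nu\|R_\nu\Phi(0)\|_{L^2}^2\lesssim\|f(0)\|_{L^2}^4 .
\]
Together with \eqref{red}, this completes the proof.
\end{proof}

Fix $(k,\theta)$. Call $w\ge0$ a \emph{test weight} if $\|wf\|_{L^2}\le[f]$ for all $(k,\theta)$-waves $f$. Let $\|G\|_{*}$ be the infimum of $\int\|F_\iota\|_{L^2}\,d\iota$ over all dominations $|G|\le\int w_\iota F_\iota\,d\iota$ in which the $w_\iota$ are test weights. The parameter $\iota$ may run over any measure space.

\begin{Proposition}\label{inh}
Every $(k,\theta)$-wave $f$ with source $G$ satisfies $[f]\lesssim\|f(0)\|_{L^2}+\|G\|_*$.
\end{Proposition}
\begin{proof}
We use the argument of Christ and Kiselev \cite{CK}. Fix a domination of $G$ and let $\Sigma=\int\|F_\iota\|_{L^2}d\iota$. Let $\mathcal U(t)$ be the unitary propagator of $i\Delta+\B_{0,\theta}$ on functions with spectrum in $\Omega_{0,\theta}$. For an interval $I'\subset I$, duality and Proposition \ref{L4} give
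\[
\Big\|\int_{I'}\mathcal U(s)^{-1}G(s)\,ds\Big\|_{L^2}\lesssim\int\|F_\iota\|_{L^2(I'\times\R^d)}d\iota\le\big(\Sigma\,\mu(I')\big)^{1/2},
\]
where $\mu(I')=\int\|F_\iota\|^2_{L^2(I'\times\R^d)}\|F_\iota\|_{L^2}^{-1}d\iota$. This is a measure on $I$ without atoms, of mass $\Sigma$. Bisect $I$ repeatedly with respect to $\mu$. The Duhamel integral up to time $t$ is the sum, over generations $p\ge1$, of the integral over the left sibling (if any) of the interval of generation $p$ that contains $t$. By Proposition \ref{L4}, generation $p$ contributes $\lesssim(2^p(2^{-p/2}\Sigma)^4)^{1/4}=2^{-p/4}\Sigma$ to the $L^4$ norm. Thus
\[
\|f\|_{L^\infty_tL^2_x}+\|f\|_{L^4}\lesssim\|f(0)\|_{L^2}+\Sigma .
\]
Finally $\||f||G|\|_{L^1}\le\Sigma\,[f]$, and $[f]$ is finite, so this term can be absorbed.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{sec6}

\subsection{The linearized equation}

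\begin{Proposition}\label{main}
Assume \eqref{H}, and let $\chi\in C^1(I;H^\infty)$ solve \eqref{lin}. For every $M$,
\[
[\chi]_k\lesssim\|\chi_k(0)\|_{L^2}+c_k^2\sum_{j\ge k-4}2^{-(j-k)/5}[\chi]_j+c_k(\tau_{M,1/2}*b)_k\sum_{j\le k-5}2^{-(k-j)(d-1)/2}[\chi]_j .
\]
\end{Proposition}
\begin{proof}
Write $P=P_{k,\theta}$, $\tilde P=\tilde P_{k,\theta}$ and $\kappa=k-C_0$. The source of the wave $P\chi$ is
\[
G=\tilde P\big([P,\A^\kappa]\chi+P(\A-\A^\kappa)\chi+PV\chi\big).
\]
Expand $\A=\sum\delta_h\A$, $V=\sum\delta_hV$ and $\chi=\sum\chi_j$, and let $G_{h,j}$ be the resulting terms. We claim that for every $M'$,
\begin{equation}\label{Ghj}
|G_{h,j}|\lesssim\Av[\beta_hW_h,|\chi_j|]\times\begin{cases}1,&j\ge k-4,\\2^{-M'(k-h)_+},&j\le k-5.\end{cases}
\end{equation}
To see this, write $\delta_h\A\chi=2i\p_a(\delta_hA_a\,\chi)-i(\p_a\delta_hA_a)\chi$. The outer derivative falls on $\tilde P$ and costs $2^k$.

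Let $j\ge k-4$. By \eqref{incr}, $|\delta_hV|+|\p\delta_hA|\lesssim\beta_hW_h$. If $h>\kappa$, then also $2^k|\delta_hA|\lesssim\beta_hW_h$. If $h\le\kappa$, the factor $2^k$ is cancelled by the commutator bound \eqref{comm}.

Let $j\le k-5$. Then $P\chi_j=0$, and each coefficient may be replaced by its part at frequency $2^k$. By \eqref{incr},
\[
|(\delta_hV)_{[k]}|+|(\p\delta_hA)_{[k]}|+2^k|(\delta_hA)_{[k]}|\lesssim2^{-M'(k-h)_+}K_k*(\beta_hW_h).
\]
This proves \eqref{Ghj}.

By \eqref{wt}, a multiple of any translate of $W_h$ or $\beta_h$ is a test weight. We put the other factor, multiplied by $\chi_j$, in $L^2$. This bounds $\|\Av[\beta_hW_h,|\chi_j|]\|_*$ by a constant times either of
\begin{equation}\label{two}
\big(1+(k-h)_+\big)c_k\,b_h\,\omega(h-j)[\chi]_j,\qquad
c_h\,\omega(h-k)\big(1+(j-h)_+\big)c_j[\chi]_j .
\end{equation}
For $j\ge k-4$, use the first bound when $h\le(j+k)/2$ and the second otherwise. Since $\omega(l)\le2^{-|l|/2}$ and $b\lesssim c$, the sum over $h$ is $\lesssim c_k^22^{-(j-k)/5}[\chi]_j$. For $j\le k-5$, use the first bound, the inequality
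\[
\omega(h-j)\le2^{-(k-j)(d-1)/2}\,2^{(k-h)(d-1)/2},
\]
and $M'=M+d$. Now apply Proposition \ref{inh}.
\end{proof}

\subsection{Global existence and uniform bounds}
Let $\gamma_k^0=2^{kd/2}\|P_k\phi\|_{L^2}\le\epsilon_*$. Apply Lemma \ref{prod} to $\psi=e^{-1}\p u$, with $X$ the $L^2$ norm at $t=0$. For every $M$ we obtain
\begin{equation}\label{data}
2^{k(d/2-1)}\|\psi_k(0)\|_{L^2}\lesssim(\tau_{M,3/4}*\gamma^0)_k .
\end{equation}
Assume \eqref{H}, and apply Proposition \ref{main} to $\psi$. After multiplication by $2^{k(d/2-1)}$, its last sum is $\sum_{j\le k-5}2^{-(k-j)/2}a_j\lesssim c_k$. Combining this with \eqref{bineq} and \eqref{data}, we find that $z=a+b$ satisfies
\begin{equation}\label{zz}
z_k\le C_M(\tau_{M,1/5}*\gamma^0)_k+C_Mc_k(\tau_{M,1/5}*z)_k\qquad\text{for every }M\ge1.
\end{equation}
Take $M=1$. Lemma \ref{seq} gives $z\lesssim\tau_{1/2,1/6}*\gamma^0$. Since $\gamma\lesssim b$, it follows that
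\begin{equation}\label{cc}
c_k\lesssim\sup_j2^{-|j-k|/100}\gamma_j^0\le\epsilon_* .
\end{equation}
So, if $\epsilon_*\ll\epsilon_0$, then \eqref{H} implies the same bound with $\epsilon_0/2$.

For $T=0$, \eqref{H} follows from \eqref{data}, whose proof may use the constant envelope $\epsilon_*$. Each $a_k+\gamma_k$ is continuous in $T$ as long as the gauge is defined. These numbers tend to zero as $|k|\to\infty$, locally uniformly in $T$. For $k\to+\infty$ this holds because $\psi\in C^1(I;H^\infty)$. For $k\to-\infty$ it holds by Bernstein's inequality, because $\|\psi_k\|_{L^\infty_tL^2_x}\to0$ and the sources stay bounded in $L^\infty_tL^2_x$. Thus the supremum in \eqref{H} is continuous in $T$, and \eqref{H} holds on the whole interval of existence. Negative times are treated in the same way.

We next let $M\ge2$ be arbitrary, without decreasing $\epsilon_*$. Let $\eta_M$ be the constant that Lemma \ref{seq} requires in order to pass from $\tau_{M,1/5}$ to $\tau_{M-1,1/6}$. Suppose that $C_Mc_k>\eta_M$ for some $k$. By \eqref{cc} there is then $j$ with $|j-k|\lesssim_M1$ and $\gamma^0_j\gtrsim_M1$. For such $k$ we have $z_k\lesssim1\lesssim_M(\tau_{M,1/5}*\gamma^0)_k$. For all other $k$ we use \eqref{zz}. In both cases
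\[
z_k\le C_M'(\tau_{M,1/5}*\gamma^0)_k+\eta_M(\tau_{M,1/5}*z)_k .
\]
Lemma \ref{seq} therefore gives, for every $M$,
\begin{equation}\label{env}
2^{kd/2}\|u_k\|_{L^\infty_tL^2_x}\lesssim b_k\lesssim_M(\tau_{M,1/6}*\gamma^0)_k .
\end{equation}
Young's inequality now yields \eqref{unif}. The energy is conserved, so $\p u$ is bounded in every $H^m$. Then $\p_tu$ is bounded in $L^2$, and $\|u-Q\|_{H^{m_0}}$ cannot blow up in finite time. Hence the solution is global.

Below we use auxiliary data of norm at most $C\epsilon_*$. We decrease $\epsilon_*$ by a fixed factor, finitely many times, so that the results already proved apply to them.

\subsection{The Lipschitz bound}
Proposition \ref{main}, the bound $b\lesssim c\le\epsilon_0$ and Lemma \ref{seq} give
\[
[\chi]_k\lesssim\sum_j\tau_{d/2-3/4,\,1/6}(k-j)\|\chi_j(0)\|_{L^2}.
\]
Thus $\sup_t\|\chi(t)\|_{\dot H^s}\lesssim\|\chi(0)\|_{\dot H^s}$ for $0\le s\le d/2-1$. By \eqref{gj} and \eqref{mult}, the same bound holds for $e\chi$.

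Let $\phi_\lambda$ be a smooth path of small data in $\Q_Q$, with solutions $u_\lambda$. We check that $u_\lambda$ is differentiable in $\lambda$. On a bounded time interval, $u_{\lambda+\eta}-u_\lambda$ is $O(|\eta|)$ in $L^2$ by Lemma \ref{diff}. By interpolation it is $O(|\eta|^{3/4})$ in every $H^m$. So the normal part of the difference quotient is $O(|\eta|^{1/2})$, and its tangential part solves \eqref{lin} up to an error $O(|\eta|^{1/2})$, in every $H^m$. The $H^m$ energy estimates for \eqref{lin} show that the quotients converge. Consequently
\begin{equation}\label{path}
\sup_t\|u_1(t)-u_0(t)\|_{\dot H^s}\lesssim\int_0^1\|\p_\lambda\phi_\lambda\|_{\dot H^s}\,d\lambda .
\end{equation}

We join $\phi$ to $\tilde\phi$ in the manner of \cite{Tat}. Let $D=\|\phi-\tilde\phi\|_{\dot H^s}>0$, and choose $k$ with $\epsilon_*2^{k(s-d/2)}\approx D$. Then $\|P_{\le k}(\phi-\tilde\phi)\|_{L^\infty}\lesssim\epsilon_*$. For large $k'$, consider the polygon with successive vertices
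\[
\phi,\ P_{\le k'}\phi,\ P_{\le k'-1}\phi,\ \dots,\ P_{\le k}\phi,\ P_{\le k}\tilde\phi,\ \dots,\ P_{\le k'}\tilde\phi,\ \tilde\phi .
\]
Its points have norm $O(\epsilon_*)$ in $B$, and by \eqref{dist} their values lie within $O(\epsilon_*)$ of $\N$. Its length in $\dot H^s$ is $\lesssim D+\sum_{j>k}\epsilon_*2^{j(s-d/2)}\lesssim D$. By \eqref{moser} and \eqref{mult}, its image under $\Pi$ is a piecewise smooth path of small data of length $O(D)$. Now \eqref{path} gives \eqref{lip}.

\subsection{Asymptotic behavior}
Since $\phi-Q\in H^\infty$, \eqref{env} gives $\sum_kb_k<\infty$, uniformly in $T$. By \eqref{bk} and Bernstein's inequality,
\[
\|\p u\|_{L^4_tL^{2d}_x(\R\times\R^d)}\lesssim\sum_kb_k<\infty .
\]
Likewise each function $t\mapsto\|u_k(t)\|_{L^\infty}$ lies in $L^4(\R)$. It is Lipschitz, so it tends to zero. It is also $O(b_k)$, and therefore $\|u(t)-Q\|_{L^\infty}\to0$. By \eqref{unif}, and \eqref{lip} with $\tilde\phi=Q$, the map $u-Q$ is bounded in every $H^m$.

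For large $t$, let $Z$ represent $u$ in holomorphic coordinates centered at $Q$ in which the Christoffel symbols vanish at $Q$. Then $\p_tZ=i\Delta Z+O(|Z||\p u|^2)$, and
\[
\||Z||\p u|^2\|_{L^{4/3}_tL^{2d/(d+1)}_x}\le\|Z\|_{L^4_tL^{2d/(d-1)}_x}\|\p u\|^2_{L^4_tL^{2d}_x}.
\]
The pair $(4,2d/(d-1))$ is Schr\"odinger admissible, and the last factor is small on $[T,\infty)$ when $T$ is large. The usual Strichartz estimates show that $e^{-it\Delta}Z(t)$ converges in $L^2$. Identifying $\C^n$ with $T_Q\N$, we have $u-Q=Z+O(|Z|^2)$. This gives scattering in $L^2$, and interpolation gives it in every $H^m$. The case $t\to-\infty$ is identical. Theorem \ref{T1} is proved.\qed

\section{Proof of Theorem \ref{T2}}

\subsection{Approximation of the data}
Let $\phi\in\mathfrak B$ and $p\ge1$. For $k\ge-p$ choose cutoffs $0\le\eta_k\le1$ with $|\p^m\eta_k|\lesssim2^{mk}$, equal to $1$ for $|x|\le2^p+2^{-k}$ and to $0$ for $|x|\ge2^p+2^{1-k}$. With $\bar\phi=(P_{\le-p}\phi)(0)$, put
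\[
w^p=\bar\phi+\eta_{-p}\,(P_{\le-p}\phi-\bar\phi)+\sum_{-p<k\le p}\eta_k\,P_k\phi .
\]
We have $\eta_{k-1}=1$ on the support of $\eta_k$. So at each point $x$, either $w^p(x)=P_{\le h}\phi(x)$ for some real $h$, or $w^p(x)=\bar\phi+O(\epsilon_1)$. By \eqref{dist}, $w^p$ stays within $O(\epsilon_1)$ of $\N$.

The derivatives of order $m\ge0$ of the $k$-th summand are $O(2^{(m-d/2)k}\gamma_k^0)$ in $L^2$. For $k=-p$ this holds with $\gamma^0_{-p}$ replaced by $\sum_{j\le-p}2^{j+p}\gamma_j^0$. With \eqref{moser}, we conclude that $\phi^p=\Pi(w^p)\in\Q_{\Pi(\bar\phi)}$ satisfies
\begin{equation}\label{appr}
\|\phi^p\|_{\dot B^{d/2}_{2,q}}\lesssim\|\phi\|_{\dot B^{d/2}_{2,q}},\qquad1\le q\le\infty .
\end{equation}
Since $w^p=P_{\le p}\phi$ for $|x|\le2^p$, we have $\phi^p\to\phi$ in $L^2_{\rm loc}$. We take $\epsilon_1\ll\epsilon_*$.

\subsection{Convergence of the solutions}
Now let $\phi^p\to\phi$ in $L^2_{\rm loc}$ be any sequence of data as in Theorem \ref{T1}, with solutions $u^p$. Let $u^{p,k}$ be the solution with datum $\Pi(P_{\le k}\phi^p)$. By \eqref{lip},
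\begin{equation}\label{tail}
\sup_t\|u^p(t)-u^{p,k}(t)\|_{L^2}\lesssim2^{-kd/2}.
\end{equation}
Fix $k$. By \eqref{moser} and \eqref{env}, $2^{jd/2}\|P_ju^{p,k}\|_{L^\infty_tL^2_x}\lesssim2^{-M(j-k)_+}$ for every $M$. Hence, uniformly in $p$,
\begin{equation}\label{Lr}
\p^mu^{p,k}\text{ is bounded in }L^\infty_tL^r_x\quad\text{whenever }m\ge1,\ 2\le r\le\infty,\ mr>d .
\end{equation}
By the Arzel\`a--Ascoli theorem, every subsequence has a further subsequence converging locally uniformly with all derivatives. Each limit is a smooth solution with datum $\Pi(P_{\le k}\phi)$ and satisfies \eqref{Lr}.

We claim that two such limits $u,\tilde u$ coincide. By \eqref{ext}, $\p_t^lu$ is a sum of terms $G(u)\p^{m_1}u\cdots\p^{m_i}u$ with $m_1+\dots+m_i=2l$. If $4l>d$, then H\"older's inequality with the exponents $4l/m_1,\dots,4l/m_i$ and \eqref{Lr} show that $\p_t^lu\in L^\infty_tL^2_x$. The same holds for its spatial derivatives, and for $\tilde u$. All time derivatives of $u-\tilde u$ vanish at $t=0$, because the equation determines them from the datum. Taylor's formula therefore gives $u-\tilde u\in C^1_tH^2_x$, and Lemma \ref{diff} shows that $u=\tilde u$.

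So $u^{p,k}$ converges as $p\to\infty$, to a limit depending only on $\phi$ and $k$. By \eqref{tail}, $u^p$ converges to a limit $S\phi$ depending only on $\phi$.

\subsection{Properties of the limit}
\emph{Part (1).} The continuity of $S$ follows from the preceding convergence by a diagonal argument. The bound \eqref{unif} with $\sigma=d/2$ follows from \eqref{appr} and Fatou's lemma.

To pass to the limit in the equation, apply Lemma \ref{flux} to $P_{k,\theta}\psi$ with $\ell=\theta$. For a smooth solution this bounds $\sup_y\|\psi_k\|_{L^2(I\times B(y,1))}$ by $C2^{-k(d-1)/2}$. By \eqref{transfer} the same bound holds for $\p u_k$. Thus $\p P_{>k}u^p$ is small in $L^2_{\rm loc}(\R^{1+d})$ for large $k$, uniformly in $p$, while $\p P_{\le k}u^p$ converges locally uniformly. So $\p u^p\to\p u$ in $L^2_{\rm loc}(\R^{1+d})$, and $u$ solves \eqref{ext}.

\emph{Part (2).} If $\phi$ is homogeneous and $\phi^p$ is as in \eqref{appr}, then $\phi^p(\lambda\,\cdot)$ is another approximation of $\phi$, with norms $O(\epsilon_1)$. Its solutions are $u^p(\lambda^2t,\lambda x)$, and the two limits agree.

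\emph{Part (3).} If $\phi-Q\in\dot H^s$, use instead
\[
\phi^p=\Pi\big(Q+(P_{\le p}-P_{\le-p})(\phi-Q)\big).
\]
For large $p$ these are small data in $\Q_Q$, because $\|P_{\le-p}(\phi-Q)\|_{L^\infty}\to0$. They converge to $\phi$ in $\dot H^s$, by the mean value formula, \eqref{moser} and \eqref{mult}. Hence $u^p\to u$ in $\dot H^s$, uniformly in $t\in\R$, and \eqref{lip} passes to the limit. By dominated convergence, so does the bound \eqref{env} for $u_k$. This gives \eqref{unif}.

It also shows that $\sup_t\|P_{>k}u(t)\|_{\dot H^\sigma}\to0$ as $k\to\infty$, uniformly for data in a convergent sequence of $\mathfrak B\cap(Q+Y)$. The frequencies below $2^k$ are controlled by the $\dot H^s$ norm. So $u-Q\in C_b(\R;Y)$, and $S$ is continuous. Finally, each $u^p$ scatters in $\dot H^s$. Scattering of $u$ in $\dot H^s$ follows by uniform convergence, and the bound on high frequencies upgrades it to $Y$.\qed

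\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{whit}]
We use a Whitney decomposition in frequency, as in \cite{TVV}. It suffices to treat scalar $f$. Let $\alpha_{\le\nu}$ and $\alpha_\nu$ be the kernels of $P_{\le\nu}$ and $P_\nu$, and put
\[
\Gamma(\alpha,\alpha')=\iiint\alpha(v)\alpha'(w)\,f(x)\overline{f(x+w)}\;\overline{f(x+v)}f(x+v+w)\,dx\,dv\,dw .
\]
This form is symmetric in $\alpha,\alpha'$. By the Cauchy--Schwarz inequality in $x$,
\[
|\Gamma(\alpha,\alpha')|\le\|\alpha\|_{L^1}\int|\alpha'(w)|\,\|f\,f(\cdot+w)\|_{L^2}^2\,dw .
\]
So $\Gamma(\alpha_{\le\nu},\alpha_{\le\nu})\to0$ as $\nu\to-\infty$. For large $\nu$ it equals $\|f\|_{L^4}^4$. By telescoping, it suffices to bound $\Gamma(\alpha_\nu,\alpha')$ for $\alpha'\in\{\alpha_{\le\nu},\alpha_{\le\nu-1}\}$.

Write $f=\sum_qf_q$, using a smooth partition of unity formed by lattice translates of one bump, adapted to cubes $q$ of diameter $2^{\nu-10}$. A quadruple of cubes contributes only if all four lie within $O(2^\nu)$ of each other, the first two are at distance $\approx2^\nu$, and the last two are at distance $\approx2^\nu$. Denote the latter relation by $q\sim q'$. Each cube occurs in $O(1)$ such quadruples, so the same Cauchy--Schwarz argument gives
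\[
|\Gamma(\alpha_\nu,\alpha')|\lesssim\sum_{q\sim q'}\iint K_\nu(x-y)\,|f_q(x)f_{q'}(y)|^2\,dx\,dy .
\]
For $q\sim q'$, the function $f_q\otimes f_{q'}$ is the frequency localization to $q\times q'$ of
\[
\Psi=\sum_{|\nu'-\nu|\le3}R_{\nu'}(f\otimes f).
\]
At a fixed point $X\in\R^{2d}$, the values of all these localizations are the Fourier coefficients of the periodization of $w\mapsto\zeta(w)\Psi(X-w)$, where $\zeta$ is the kernel of the bump. By Parseval's identity and the Cauchy--Schwarz inequality (compare \cite{RdF}),
\[
\sum_{q\sim q'}|f_q\otimes f_{q'}|^2\lesssim(K_\nu\otimes K_\nu)*|\Psi|^2 .
\]
Since $K_\nu*K_\nu*K_\nu\lesssim K_\nu$, we get $|\Gamma(\alpha_\nu,\alpha')|\lesssim\iint K_\nu(x-y)|\Psi|^2$. Summing over $\nu$ proves the lemma.
\end{proof}

\end{document}
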